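\documentclass[a4paper,11pt]{amsart}

\usepackage[text={400pt,660pt},centering]{geometry}
\usepackage{amsthm,amssymb,amsmath,amsfonts,mathrsfs,mathtools}
\usepackage{esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\numberwithin{proposition}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Er}{\mathbb{E}_{\rho}}
\renewcommand{\Pr}{\mathbb{P}_{\rho}}
\newcommand{\EE}{\mathbf{E}}
\renewcommand{\a}{\mathbf{a}}
\newcommand{\ab}{\overline{\mathbf{a}}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Rd}{{\mathbb{R}^d}}
\newcommand{\eps}{\varepsilon}
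\renewcommand{\d}{{\mathrm{d}}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cK}{\mathscr{K}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cu}{\square}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\id}{\mathsf{Id}}
\newcommand{\GK}{\mathsf{GK}}
\newcommand{\res}{\mathsf{r}}
\newcommand{\bmu}{\boldsymbol{\mu}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}

\title[Optimal rates for equilibrium fluctuations]{Optimal rates for the equilibrium fluctuations of interacting particle systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study non-gradient systems of interacting diffusions in $\Rd$ that are reversible for the Poisson measures. Gu, Mourrat and Nitzschner \cite{GMN} showed that their two-point function approaches the homogenized heat kernel at rate $t^{-\beta}$, for a small non-explicit $\beta$. Under the same assumptions, we obtain the optimal rate, which is $t^{-1/2}$ for $d=1$, $t^{-1}\log t$ for $d=2$, and $t^{-1}$ for $d \ge 3$, and we identify the correction at this order. We also give matching upper and lower bounds for the error in the localized Green--Kubo formula.
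\end{abstract}
\maketitle

\section{Introduction}

Let $\mathcal M_\delta(\Rd)$ be the set of locally finite sums of Dirac masses on $\Rd$. Let $\Pr$ be the law of the Poisson point process of intensity $\rho>0$, with expectation $\Er$ and canonical variable $\mu$. We work with the model of \cite{bulk,GMN}. It is specified by a measurable map $\a_\circ : \mathcal M_\delta(\Rd) \to \R^{d\times d}_{\mathrm{sym}}$, on which we make two assumptions.
\begin{itemize}
\item \emph{Uniform ellipticity}: $\id \le \a_\circ(\mu) \le \Lambda\, \id$ for some $\Lambda<+\infty$ and all $\mu$.
\item \emph{Finite range of dependence}: $\a_\circ(\mu)$ is determined by the restriction of $\mu$ to the open unit ball $B_1$.
\end{itemize}
A particle at $x$ diffuses with the matrix $\a(\mu,x) := \a_\circ(\tau_{-x}\mu)$, where $\tau_{-x}\mu := \mu(x+\cdot)$. More precisely, the process $(\bmu_t)_{t\ge0}$ and its semigroup $(P_t)_{t \ge 0}$ are those of the Dirichlet form
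\begin{equation}\label{e.form}
\Ee(F,F) := \Er\Big[\int_\Rd \frac12 \nabla F\cdot \a \nabla F \,\d\mu\Big],
\end{equation}
where $\nabla F(\mu,x)$ is the gradient of $F$ in the position of the particle at $x$. The construction can be found in \cite[Section~2.4]{GMN}. We always start the process from $\Pr$, and write $\EE$ for the resulting expectation.

For real $f \in L^1(\Rd)\cap L^2(\Rd)$, the density fluctuation field and its rescaled version are
\[
Y_t(f) := \int_\Rd f\,\d\bmu_t - \rho\int_\Rd f(x) \, \d x, \qquad Y^N_t(f) := N^{-\frac d2}\, Y_{N^2t}\big(f(\cdot/N)\big).
\]
Let $\ab = \ab(\rho)$ be the bulk diffusion matrix, whose definition is recalled in Section~\ref{ss.bulk}. With $\hat f(k) := \int e^{-ik\cdot x}f(x)\,\d x$, the limiting covariance is
\[
\mathsf C_t(f,g) := \rho\int_\Rd e^{-\frac t2 k\cdot\ab k}\,\hat f(k)\overline{\hat g(k)}\,\frac{\d k}{(2\pi)^d}.
\]
This is $\rho$ times the pairing of $f$ and $g$ through the heat kernel of $\frac12\nabla\cdot\ab\nabla$. According to \cite[Theorem~1.1]{GMN}, the difference between $\EE[Y_t(f)Y_s(g)]$ and $\mathsf C_{t-s}(f,g)$ is at most $C(t-s)^{-\beta}\|f\|_{L^2}\|g\|_{L^2}$. The exponent $\beta(d,\Lambda,\rho)>0$ obtained there is not explicit, and is at most $1/16$. We replace this rate by
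\begin{equation}\label{e.omega}
\omega_d(t) := \begin{cases} (1+t)^{-1/2} & \text{if } d=1,\\ (1+t)^{-1}\log(2+t) & \text{if } d=2,\\ (1+t)^{-1} & \text{if } d\ge3.\end{cases}
\end{equation}

\begin{theorem}[Optimal rate for two-point functions]\label{t.main}
There is a constant $C(d,\Lambda,\rho)<+\infty$ such that, for all $f,g\in L^1(\Rd)\cap L^2(\Rd)$ and $t>s\ge0$,
\[
\big|\EE[Y_t(f)Y_s(g)] - \mathsf C_{t-s}(f,g)\big| \le C\,\omega_d(t-s)\,\|f\|_{L^2}\|g\|_{L^2}.
\]
\end{theorem}

We prove optimality by computing the term of order $\omega_d$. The map $\rho\mapsto\ab(\rho)$ is smooth by \cite{smooth}, and we denote its derivative by $\ab'$.

\begin{theorem}[Next-order correction]\label{t.next}
For all $f,g\in L^1(\Rd)\cap L^2(\Rd)$ and $t>s\ge0$,
\[
\lim_{N\to\infty}\frac{\EE[Y^N_t(f)Y^N_s(g)] - \mathsf C_{t-s}(f,g)}{\omega_d(N^2)} = \rho\int_\Rd\Theta(k,t-s)\,\hat f(k)\overline{\hat g(k)}\,\frac{\d k}{(2\pi)^d},
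\]
where
\begin{equation}\label{e.Theta}
\Theta(k,t) = e^{-\frac t2k\cdot\ab k}\times
\begin{cases}
\displaystyle \frac{\rho\,(\ab' k^2)^2}{8}\int_0^t \frac{(t-u)\,e^{u\ab k^2/4}}{\sqrt{4\pi\ab u}}\,\d u & \text{if } d=1,\\[3mm]
\displaystyle \frac{\rho\,(k\cdot\ab'k)^2\,t}{32\pi\sqrt{\det\ab}} & \text{if } d=2,\\[3mm]
t\,\mathsf B(k) - k\cdot\mathbf mk & \text{if } d\ge3.
\end{cases}
\end{equation}
Here $\mathsf B$ is a homogeneous polynomial of degree four, and $\mathbf m$ is a positive semi-definite matrix that vanishes if and only if $\ab = \Er[\a_\circ(\mu+\delta_0)]$. Moreover, for every $d \ge 1$, $\Lambda>1$ and $\rho>0$, there is an admissible $\a_\circ$ for which $\Theta \not\equiv 0$.
\end{theorem}

The equality $\ab = \Er[\a_\circ(\mu+\delta_0)]$ says that the dynamical part of the Green--Kubo formula vanishes, as it does for gradient systems. For $d\ge3$, the rate in Theorem~\ref{t.main} is thus attained by every model for which this equality fails. For $d\le2$, it is attained whenever $\ab'(\rho)\neq0$. We do not determine the exact rate for the remaining models.

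The same method gives the optimal form of the second main result of \cite{GMN}. Set $\cu_m := (-3^m/2,3^m/2)^d$. Let $P^{(m)}_t$ be the semigroup of the form \eqref{e.form} restricted to the space $\cH^1_0(\cu_m)$ of Section~\ref{ss.chaos}. The integrated current $F_{p,m}$ is the element of the dual space $\cH^{-1}(\cu_m)$ given by $v\mapsto-\frac12\Er[\int_{\cu_m}p\cdot\a\nabla v\,\d\mu]$. The localized Green--Kubo expression is
\begin{multline*}
\GK(\lambda,m,p) := \frac12\Er[p\cdot\a_\circ(\mu+\delta_0)p] \\ - \frac1{\rho|\cu_m|}\int_0^{\infty}e^{-\lambda t}\big\la F_{p,m},P_t^{(m)}F_{p,m}\big\ra_{\cH^{-1},\cH^1_0}\,\d t.
\end{multline*}
For $\lambda\le1$, \cite[Theorem~1.2]{GMN} bounds its distance to $\frac12p\cdot\ab p$ by $C(\lambda^{\alpha/(2+2\alpha)}+3^{-\alpha m})$, with a non-explicit $\alpha>0$.

\begin{theorem}[Optimal Green--Kubo formula]\label{t.gk}
There is a constant $C(d,\Lambda,\rho)<+\infty$ such that, for all $m\in\N$, $\lambda\ge0$ and $|p|\le1$,
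\[
0\le\GK(\lambda,m,p) - \frac12p\cdot\ab p\le C\big(\min(\lambda,1)+3^{-m}\big).
\]
If $p\cdot\ab p=\Er[p\cdot\a_\circ(\mu+\delta_0)p]$, then the difference vanishes identically. Otherwise it is at least $c(\min(\lambda,1)+3^{-m})$, for some $c>0$ independent of $\lambda$ and $m$.
\end{theorem}

The case $\lambda=0$ shows that the finite-volume matrices $\ab(\cu_m)$ of \cite{bulk} converge at rate $3^{-m}$.

The three theorems rest on one estimate. In the chaos expansion, the infinite-volume corrector is a sequence of translation-invariant functions of $2,3,4,\ldots$ points. We prove that the $L^2$ norm of its gradient, restricted to tuples of diameter larger than $R$, is $O(R^{-s})$ for every $s<1+\frac d2$. The kernels with many points are controlled by Hardy's inequality, whose constant improves with the dimension. Each of the finitely many other kernels is close, at large distance, to a harmonic function in an exterior domain. This function has no monopole term because the flux is divergence-free, and no dipole term because the particles are indistinguishable. As a result, the corrector is square integrable in every dimension.

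\subsection*{Related works}
Equilibrium fluctuations of non-gradient models were identified, without rates, in \cite{chang,funaki,lu}; see \cite{spohn} for background. The quantitative theory started with \cite{bulk} and \cite{GMN}. It was extended to non-gradient exclusion processes in \cite{FGW} and \cite{GY}; see also \cite{GYZ} for additive functionals. The paper \cite{GY} combines two-scale and chaos expansions, as we do. The rates in \cite{FGW,bulk,GMN,GY} involve small unspecified exponents, and we know of no optimal rate for these problems. The only homogenization result that we import is the main theorem of \cite{bulk}. For elliptic equations with random coefficients, optimal rates go back to \cite{GO}; see also \cite{AKM}.

The orders \eqref{e.omega}, and the fact that the correction in low dimension is determined by~$\ab'$, were predicted in the physics literature from an effective field theory \cite{CDH,MAD}. Theorem~\ref{t.next} confirms this prediction for the present model. For instance, when $d=1$, integrating \eqref{e.Theta} over $k$ gives the coefficient in \cite[(3)]{MAD}, with $D=\ab/2$ and $\chi=\rho$.

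Several of our tools are borrowed. Decompositions by degree are a standard device for particle systems \cite{LOV,LY}. Lemma~\ref{l.flux} is the flux replacement of \cite[Section~3]{GMN}, which we use within Tartar's method of oscillating test functions. The iteration in Section~\ref{s.corr} adapts the compactness method of \cite{AL} to exterior domains; multipole expansions in random media are studied in \cite{BGO}. Section~\ref{s.two} follows the Bloch wave approach to operator estimates \cite{BS}. Formula \eqref{e.deriv2} and the coupling used to prove it are infinite-volume versions of those in \cite{smooth}.

\subsection*{Organization of the paper}
Section~\ref{s.prelim} sets up the chaos expansion and the Fourier decomposition of the semigroup. The decay of the corrector is proved in Section~\ref{s.corr}. Theorems~\ref{t.main}, \ref{t.next} and~\ref{t.gk} are deduced from it in Sections~\ref{s.two}, \ref{s.next} and~\ref{s.gk} respectively.

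\section{Preliminaries}\label{s.prelim}

Unless stated otherwise, constants depend only on $(d,\Lambda,\rho)$ and on their subscripts. Hilbert spaces are complex, and inner products are antilinear in the first argument.

\subsection{Configuration space and chaos expansion}\label{ss.chaos}
We write $\cL^2$ for $L^2(\Pr)$, with values in $\mathbb C$ or $\mathbb C^d$, and $\|\cdot\|$, $\la\cdot,\cdot\ra$ for its norm and inner product. Let $\F_U$ be the $\sigma$-algebra generated by the configuration in $U$. A function is \emph{local} if it is $\F_U$-measurable for some bounded $U$. We set
\[
F^x := F\circ\tau_{-x},\qquad D_yF(\mu) := F(\mu+\delta_y)-F(\mu),\qquad a(\mu) := \a_\circ(\mu+\delta_0).
\]
The \emph{kernels} of $F\in\cL^2$ are the functions $F_n(y_1,\ldots,y_n) := \Er[D_{y_1}\cdots D_{y_n}F]$, for $n\ge0$. By the Fock space representation \cite[Chapter~18]{LP},
\begin{equation}\label{e.fock}
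\|F\|^2 = \sum_{n\ge0}\frac{\rho^n}{n!}\int|F_n|^2,\qquad \rho\int_\Rd\|D_yF\|^2\,\d y = \sum_{n\ge1}n\frac{\rho^n}{n!}\int|F_n|^2,
\end{equation}
and every sequence of symmetric functions for which the first sum is finite comes from some $F \in \cL^2$. The kernels of $\Er[F\,|\,\F_U]$ are $\1_{U^n}F_n$. If $F$ is $\F_U$-measurable and $G$ is $\F_{U^c}$-measurable, then $(FG)_{l+n}(z,y) = F_l(z)G_n(y)$ for $z\in U^l$ and $y\in(U^c)^n$.

For $U$ open, $\cC^\infty(U)$ is the space of functions that depend smoothly on the positions of the particles in $U$. As in \cite{bulk,GMN}, the space $\cH^1(U)$ is obtained from it by completion for the squared norm $\|F\|^2+\Er[\int_U|\nabla F|^2\,\d\mu]$. The subspace $\cH^1_0(U)$ is the closure of the smooth functions that are $\F_K$-measurable for some compact $K\subseteq U$. The domain of $\Ee$ is $\cH^1 := \cH^1(\Rd)$.

Define $\partial F(x) := \nabla F(\mu+\delta_x,x) = \nabla_xD_xF$. Mecke's formula gives
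\begin{equation}\label{e.mecke}
\Er\Big[\int_U\overline{\nabla F}\cdot\a\nabla F\,\d\mu\Big] = \rho\int_U\la\partial F(x),a^x\partial F(x)\ra\,\d x,
\end{equation}
and the kernels of $\partial F(x)$ are $\nabla_xF_{n+1}(x,\cdot)$. A function with finitely many nonzero kernels, all in $C_c^\infty$, is smooth. By approximation, it follows that $\cH^1$ consists exactly of the $F\in\cL^2$ such that $\sum_n\frac{\rho^n}{n!}\int|\nabla F_n|^2<\infty$, and that $\cH^1_0(U)$ consists of the $F\in\cH^1$ such that $F_n\in H^1_0(U^n)$ for all $n \ge 1$.

\subsection{The bulk diffusion matrix}\label{ss.bulk}
For $U=\cu_m$, define symmetric matrices $\ab(U)$ and $\ab_*(U)$ by the following problems over real functions:
\begin{align}
\frac12p\cdot\ab(U)p &:= \inf_{v\in\cH^1_0(U)}\fint_U\frac12\la p+\partial v(x),a^x(p+\partial v(x))\ra\,\d x,\label{e.dir}\\
\frac12p\cdot\ab_*^{-1}(U)p &:= \sup_{u\in\cH^1(U)}\fint_U\Big(\la p,\partial u(x)\ra-\frac12\la\partial u(x),a^x\partial u(x)\ra\Big)\d x.\label{e.neu}
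\end{align}
Both lie between $\id$ and $\Lambda\id$, and $\ab := \lim_m\ab(\cu_m)$. The main result of \cite{bulk}, in the form recalled in \cite[Section~2.3]{GMN}, is that for some $\alpha(d,\Lambda,\rho)>0$,
\begin{equation}\label{e.bulk}
|\ab(\cu_m)-\ab|+|\ab_*(\cu_m)-\ab|\le C3^{-\alpha m}.
\end{equation}

\begin{lemma}\label{l.flux}
Let $U=\cu_m$, let $q \in \Rd$ be a unit vector, and let $\varphi\in\cH^1_0(U)$ be the centered minimizer in \eqref{e.dir} for the slope $q$. Set $\mathsf j(x) := a^x(q+\partial\varphi(x))-\ab q$. Then $\|\varphi\|\le C_m$, and for every $w\in\cH^1(U)$,
\begin{equation}\label{e.flux}
\Big|\fint_U\la \mathsf j(x),\partial w(x)\ra\,\d x\Big|\le C3^{-\frac{\alpha m}2}\Big(\fint_U\|\partial w(x)\|^2\,\d x\Big)^{\frac12}.
\end{equation}
\end{lemma}
\begin{proof}
The bound on $\varphi$ follows from the Poincar\'e inequality $\|\varphi\|^2 \le C\diam(U)^2\Er[\int_U|\nabla\varphi|^2\d\mu]$ of \cite[Proposition~3.3]{bulk}. For $p=\ab_*(U)q$, the concave quadratic functional in \eqref{e.neu} has maximum $\frac12q\cdot\ab_*(U)q$. Since $\int_U\Er[\partial\varphi]=0$, its value at $u=\int_Uq\cdot x\,\d\mu(x)+\varphi$ is $q\cdot\ab_*(U)q-\frac12q\cdot\ab(U)q$. By \eqref{e.bulk}, the two values differ by at most $C3^{-\alpha m}$. Hence the derivative of the functional at $u$ in the direction $w$ is bounded by the right side of \eqref{e.flux}. Replacing $\ab_*(U)$ by $\ab$ in this derivative, again by \eqref{e.bulk}, gives the claim.
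\end{proof}

\subsection{Translation-invariant kernels}
For $n\ge0$, let $E_n$ be the space of tuples $(x_0,\ldots,x_n)\in(\Rd)^{n+1}$ modulo translations. We identify it with $(\Rd)^n$ through $y_j=x_j-x_0$. Permutations of the $n+1$ points act linearly on $E_n$ and preserve the Lebesgue measure. A function on $E_n$ is called \emph{symmetric} if it is invariant under all of them. We set
\[
\bar x := \frac1{n+1}\sum_{j=0}^nx_j,\qquad b := \bar x-x_0,\qquad\ell := \diam\{x_0,\ldots,x_n\},
\]
and note that $|b|\le\ell$. The kernels $V_n$ of an element $V\in\cL^2$ will be viewed as functions on $E_n$; they are invariant only under the permutations that fix $x_0$. Expressions such as $\ell^sV$, $\1_{\{\ell>R\}}V$ or $e^{ik\cdot b}V$ always mean that \emph{each kernel} is multiplied by the given function. By contrast, $aV$ is the product of the random variables $a$ and $V$.

Let $\ell'$ be the diameter of $\{x_0\}\cup\{x_j:|x_j-x_0|\ge1\}$, so that $\ell'\le\ell\le\ell'+2$. In the factorization $\cL^2=L^2(\F_{B_1})\otimes L^2(\F_{B_1^c})$, multiplication by $a$ acts on the first factor, and functions of $\ell'$ act on the second. These operations therefore commute. In particular, for every $R\ge0$,
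\begin{equation}\label{e.local}
\|\1_{\{\ell>R+2\}}\,aV\|\le\Lambda\|\1_{\{\ell>R\}}V\|.
\end{equation}

Let $\psi=(\psi_n)_{n\ge0}$ be a sequence of symmetric functions on the spaces $E_n$. We denote by $\nabla\psi$ and $\tilde\psi$ the elements of $\cL^2$ with kernels $\nabla_{x_0}\psi_n$ and $\psi_n/(n+1)$, when they exist. Define
\[
\|\psi\|_\cK^2 := \sum_{n\ge0}\frac{\rho^n}{(n+1)!}\int_{E_n}|\psi_n|^2 .
\]
Then $\|\tilde\psi\|\le\|\psi\|_\cK$ and, by symmetry,
\begin{equation}\label{e.sym}
\|\nabla\psi\|^2 = \sum_{n\ge1}\frac{\rho^n}{(n+1)!}\int_{E_n}\sum_{j=0}^n|\nabla_{x_j}\psi_n|^2.
\end{equation}
This identity remains true with a symmetric weight on both sides. Let $\cK$ be the space of the $\psi$ with $\|\psi\|_\cK<\infty$, and let $\cK^1 := \{\psi\in\cK:\|\nabla\psi\|<\infty\}$. The space of gradients
\[
\cG := \big\{\nabla\psi \,:\, \psi_n\in H^1_{\mathrm{loc}}(E_n)\text{ symmetric},\ \|\nabla\psi\|<\infty\big\}
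\]
is a closed subspace of $\cL^2$, and its elements have mean zero. In any dimension, a square-integrable gradient on a Euclidean space is a limit of gradients of $C_c^\infty$ functions. Hence $\nabla\cK^1$ is dense in $\cG$.

\begin{lemma}[Hardy's inequality]\label{l.hardy}
Let $n\ge1$ and $\theta\in\{-1,0\}$ satisfy $nd+2\theta>0$. Let $h\in H^1_{\mathrm{loc}}(E_n)$ be symmetric, with $\ell^{\theta+1}\nabla_{x_0}h\in L^2$. Then $h$ has the same limit $h(\infty)$ along almost every ray, and for every $r\ge0$,
\[
\int_{\{\ell>r\}}\ell^{2\theta}|h-h(\infty)|^2\le\frac{36}n\int_{\{\ell>r\}}\ell^{2\theta+2}\sum_{j=0}^n|\nabla_{x_j}h|^2.
\]
\end{lemma}
\begin{proof}
Put $\gamma := nd+2\theta\ge n/3$. The function $\ell$ is a norm on $E_n$. In the polar coordinates $y=t\omega$ with $\ell(\omega)=1$, we have $|\partial_th|^2\le n\sum_j|\nabla_{x_j}h|^2$. Thus $\int_1^\infty|\partial_th|^2t^{\gamma+1}\d t$ is finite on almost every ray, and the limit exists. If $nd=1$, it does not depend on the ray because $h$ is even. If $nd\ge2$, the assumption forces the gradient of $h(t\,\cdot)$ on the unit sphere to tend to $0$ in $L^2$ along some sequence $t\to\infty$, with the same conclusion. We finish by applying on each ray the inequality $\int_r^\infty|u|^2t^{\gamma-1}\d t\le4\gamma^{-2}\int_r^\infty|u'|^2t^{\gamma+1}\d t$, valid when $u(\infty)=0$.
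\end{proof}

\subsection{Fourier decomposition of the semigroup}
For $k\in\Rd$ and $\psi,\psi'\in\cK^1$, set
\[
\nabla_k\psi := e^{ik\cdot b}(\nabla\psi+ik\tilde\psi),\qquad\Ee_k(\psi,\psi') := \frac12\la\nabla_k\psi,a\nabla_k\psi'\ra.
\]
Since $\sum_j\nabla_{x_j}\psi_n=0$, symmetry gives
\begin{equation}\label{e.pyth}
\|\nabla_k\psi\|^2=\|\nabla\psi\|^2+|k|^2\|\tilde\psi\|^2.
\end{equation}
The form $\Ee_k$ is thus closed on $\cK^1$. We denote by $H_k\ge0$ the associated self-adjoint operator on $\cK$.

For a local $F\in\cL^2$, and for a compactly supported $\Xi\in L^2(\Rd;\cL^2)$, define $T_kF\in\cK$ and $T_k\Xi\in\cL^2$ by
\begin{align*}
(T_kF)_n(x_0,\ldots,x_n) &:= \int_\Rd e^{-ik\cdot(\bar x+z)}F_{n+1}(x_0+z,\ldots,x_n+z)\,\d z,\\
T_k\Xi &:= \int_\Rd e^{-ik\cdot x}\,\Xi(x)^{-x}\,\d x.
\end{align*}
Differentiating the kernels, we find for local $F\in\cH^1$ that $T_kF\in\cK^1$ and
\begin{equation}\label{e.T}
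\nabla_kT_kF=T_k\partial F.\quad\text{Also,}\quad\la T_k\Xi,Q\ra=\int_\Rd\la\Xi(x),e^{ik\cdot x}Q^x\ra\,\d x\quad\text{for }Q\in\cL^2.
\end{equation}
The map $F\mapsto(T_kF)_k$ is the Fourier transform in the variable $\bar x$. It extends to a unitary map from the centered elements of $\cL^2$ onto $L^2(\Rd,\rho(2\pi)^{-d}\d k;\cK)$. By \eqref{e.mecke}, \eqref{e.T} and Plancherel's theorem,
\[
\Ee(F,F)=\rho\int_\Rd\Ee_k(T_kF,T_kF)\,\frac{\d k}{(2\pi)^d},
\]
and $F\in\cH^1$ exactly when the right side is finite. Hence $T_kP_tF=e^{-tH_k}T_kF$ for almost every $k$. Let $\Omega := (1,0,0,\ldots)\in\cK$. The only nonzero kernel of $Y_0(f)$ is $f$, so $T_kY_0(f)=\hat f(k)\Omega$. We conclude that
\begin{equation}\label{e.S}
\EE[Y_t(f)Y_s(g)]=\rho\int_\Rd S(k,t-s)\hat f(k)\overline{\hat g(k)}\frac{\d k}{(2\pi)^d},\quad S(k,t) := \la\Omega,e^{-tH_k}\Omega\ra_\cK.
\end{equation}

\section{Decay of the corrector}\label{s.corr}

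For $p\in\Rd$, the Lax--Milgram lemma provides a unique $\nabla\phi_p\in\cG$ such that
\begin{equation}\label{e.corr}
V_p := p+\nabla\phi_p\quad\text{and}\quad Q_p := aV_p\quad\text{satisfy}\quad Q_p\perp\cG.
\end{equation}
These fields are real and linear in $p$, and $\|V_p\|^2\le\Lambda|p|^2$. Each $\phi_{p,n}$ is defined up to a constant. We take $\phi_{p,0}=0$, and we impose $\phi_{p,n}(\infty)=0$ whenever Lemma~\ref{l.hardy} applies. For now this covers $nd\ge3$. Once the bound on $V_p$ below is proved, it covers all $n \ge 1$.

\begin{proposition}[Decay of the corrector]\label{p.decay}
For every $0 < s<1+\frac d2$ and $p\in\Rd$,
\[
\|(1+\ell)^sV_p\|+\|(1+\ell)^sQ_p\|\le C_s|p|,\qquad\|\phi_p\|_\cK\le C|p|.
\]
\end{proposition}

In the later sections we only use the case $s=5/4$.

\subsection{Flux replacement in a fixed chaos}
We first show that $aV$ may be replaced by $\ab V$ when it is tested against a slowly varying kernel. The lemma is stated for a triple $(k,V,f)$ of one of two types, the second of which is needed only in Section~\ref{s.next}.
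\begin{itemize}
\item[(a)] $k=0$, $V=V_p$ and $f=0$.
\item[(b)] $k\in\Rd$, $V=\nabla_ku$ and $f=2H_ku$, with $u$ in the domain of $H_k$.
\end{itemize}
In both cases,
\begin{equation}\label{e.eq}
\la\nabla_k\psi,aV\ra=\la\psi,f\ra_\cK\qquad\text{for all }\psi\in\cK^1.
\end{equation}

\begin{lemma}\label{l.replace}
(1) Let $n\ge1$, $m\in\N$, $R\ge0$ and $K_m := 4\sqrt d\,3^m$. Let $G\in\cL^2$ have a single nonzero kernel $G_n\in H^1(E_n;\mathbb C^d)$, which vanishes outside $\{\min_j|y_j|\ge K_m,\ \ell\ge R+K_m\}$. Then, for $(k,V,f)$ as above,
\begin{multline*}
|\la G,(a-\ab)V\ra|\le\Big(C3^{-\frac{\alpha m}2}\|G\|+C_{n,m}\big(\|\nabla G_n\|_{L^2}+|k|\|G\|\big)\Big)\|\1_{\{\ell>R\}}V\| \\ +C_{n,m}\|G\|\|f\|_\cK.
\end{multline*}

(2) We have $\Er[Q_p]=\ab p$. Consequently,
\begin{equation}\label{e.energy}
p\cdot\ab p=\la V_p,aV_p\ra=\Er[p\cdot ap]-\la\nabla\phi_p,a\nabla\phi_p\ra.
\end{equation}
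\end{lemma}

\begin{proof}
For (1), by linearity and approximation, we may take $G=Iq$, where $q$ is a basis vector and $I$ is scalar, with a kernel $g\in C_c^\infty$ supported in $\{\min_j|y_j|\ge K_m-1,\ \ell\ge R+K_m-1\}$. Let $U=\cu_m$, $\varphi$ and $\mathsf j$ be as in Lemma~\ref{l.flux}, and let $U^+ := \cu_{m+1}$. For $x\in U$, the variables $a^x$ and $\mathsf j(x)$ are $\F_{U^+}$-measurable, while $I$ depends only on the configuration outside $U^+$. Moreover,
\begin{equation}\label{e.far}
\diam\{x,y_1,\ldots,y_n\}>R+2\qquad\text{for all }x\in U,\ y\in\supp g.
\end{equation}
We write $V(x) := e^{ik\cdot x}V^x$ and $A := \|\1_{\{\ell>R\}}V\|$.

\smallskip
\textit{Step 1: averaging over $U$.} By stationarity,
\[
\la Iq,(a^x-\ab)V(x)\ra=\la e^{-ik\cdot x}I^{-x}q,(a-\ab)V\ra.
\]
For $x\in U$, the kernel of $e^{-ik\cdot x}I^{-x}-I$ is supported in $\{\ell>R+2\}$, and its norm is at most $C_{n,m}(\|\nabla g\|_{L^2}+|k|\|I\|)$. By \eqref{e.local}, it therefore suffices to estimate
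\begin{equation}\label{e.split}
\fint_U\la Iq,(a^x-\ab)V(x)\ra\,\d x=\fint_U\la I\,\mathsf j(x),V(x)\ra\,\d x-\fint_U\la I\,\partial\varphi(x),a^xV(x)\ra\,\d x.
\end{equation}

\smallskip
\textit{Step 2: the first term in \eqref{e.split}.} Its integrand is $\la\mathsf j(x),\Xi(x)\ra$, with $\Xi(x) := \Er[\bar IV(x)\,|\,\F_{U^+}]$. Put $u := \phi_p$ in case (a). For $z\in(U^+)^l$, the kernel of order $l$ of $\Xi(x)$ is
\begin{align*}
\frac{\rho^n}{n!}\int\overline{g(y)}\,e^{ik\cdot x}V_{l+n}(x,z,y)\,\d y&=\nabla_xw_{l+1}(x,z),\\
\text{where}\quad w_{l+1}(x,z) &:= \frac{\rho^n}{n!}\int\overline{g(y)}\,\big(e^{ik\cdot\bar x}u_{l+n}\big)(x,z,y)\,\d y.
\end{align*}
The Cauchy--Schwarz inequality and \eqref{e.far} give
\[
\|\Xi(x)\|^2\le\|I\|^2\sum_{l\ge0}\frac{\rho^{l+n}}{l!\,n!}\int_{(U^+)^l\times\supp g}|V_{l+n}(x,\cdot)|^2\le\|I\|^2A^2.
\]
Each $w_{l+1}$ is a symmetric element of $H^1((U^+)^{l+1})$. Once extended by zero, any finite number of these functions are the kernels of an element of $\cH^1(U)$. Hence $\Xi$ is a limit in $L^2(U;\cL^2)$ of fields $\partial w$ with $w\in\cH^1(U)$. By \eqref{e.flux}, the first term in \eqref{e.split} is at most $C3^{-\alpha m/2}\|I\|A$ in absolute value.

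\smallskip
\textit{Step 3: the second term in \eqref{e.split}.} The function $I\varphi$ is local and belongs to $\cH^1$. Since $I$ and $\varphi$ depend on disjoint regions, $\partial(I\varphi)=I\partial\varphi+\varphi\,\partial I$. We take $\psi=T_k(I\varphi)$ in \eqref{e.eq} and use \eqref{e.T} to get
\begin{equation}\label{e.step3}
\int_U\la I\,\partial\varphi(x),a^xV(x)\ra\,\d x=\la T_k(I\varphi),f\ra_\cK-\la T_k(\varphi\,\partial I),aV\ra.
\end{equation}
Consider a tuple at which a kernel of $I\varphi$ or of $\varphi\,\partial I(x)$ is nonzero, where $x$ is counted as one of the points in the latter case. Exactly $n$ of its points lie outside $U$, and they form an element of $\supp g$. At least one point lies in $U$, because $\varphi$ is centered. This has two consequences. First, by \eqref{e.far}, the kernels of $T_k(\varphi\,\partial I)$ are supported in $\{\ell>R+2\}$. Second, one of the first $n+1$ points lies in $U$, so for a given tuple, the integral over translations that defines $T_k$ runs over a set of measure at most $(n+1)|U|$. By the Cauchy--Schwarz inequality and independence,
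\[
\|T_k(I\varphi)\|_\cK\le C_{n,m}\|I\|,\qquad\|T_k(\varphi\,\partial I)\|\le C_{n,m}\|\nabla g\|_{L^2}.
\]
We insert this in \eqref{e.step3} and use \eqref{e.local}. This proves (1).

\smallskip
\textit{Step 4: proof of (2).} Take $I=1$ in \eqref{e.split}, in case (a). The left side is $q\cdot(\Er[Q_p]-\ab p)$. The second term on the right vanishes, because $\la\nabla T_0\varphi,Q_p\ra=0$. Step~2 applies to the first term, with $w_1(x)=p\cdot x$ and $w_{l+1}=\phi_{p,l}$ for $l \ge 1$, and bounds it by $C3^{-\alpha m/2}|p|$. We let $m\to\infty$. The identities \eqref{e.energy} then follow from $\la\nabla\phi_p,Q_p\ra=0$.
\end{proof}

\subsection{Iteration over scales}
Until the end of this section, $p$ is a unit vector and is dropped from the notation. We set
\[
\kappa(R) := \|\1_{\{\ell>R\}}V\|.
\]

\begin{lemma}\label{l.low}
For every $n\ge1$, there exist $C_n,M_n<+\infty$ with the following property. For every $M\ge M_n$, there is $R_0(n,M,d,\Lambda,\rho)$ such that, for all $R\ge R_0$,
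\[
\inf_{c\in\R}\|\phi_n-c\|_{L^2(\{MR<\ell<2MR\})}\le C_nM^{-\frac d2}R\,\kappa(R).
\]
\end{lemma}

\begin{proof}
\textit{Step 1: exterior harmonic functions.} Let $O := \{\ell>2\}\subseteq E_n$, and let $\id\le\mathbf b\le\Lambda\id$ be a constant symmetric matrix. Let $h\in H^1_{\mathrm{loc}}(O)$ be symmetric, with $\nabla_{x_0}h\in L^2(O)$. Suppose that
\begin{equation}\label{e.harm}
\int_O\nabla_{x_0}\psi\cdot\mathbf b\nabla_{x_0}h=0
\end{equation}
for every symmetric $\psi\in C^\infty(E_n)$ \emph{whose gradient} has compact support in $O$. We claim that, for $M$ larger than some $M_n$,
\begin{equation}\label{e.harm2}
\inf_{c \in \R}\|h-c\|_{L^2(\{M<\ell<2M\})}\le C_n'M^{-\frac{nd}2}\|\nabla_{x_0}h\|_{L^2(O)}.
\end{equation}
Symmetrizing test functions shows that $\sum_j\nabla_{x_j}\cdot\mathbf b\nabla_{x_j}h=0$ in $O$. This operator is the Laplacian for a Euclidean norm $|\cdot|_{\mathbf b}$ on $E_n$. The norm is symmetric, and it is equivalent to $\ell$ with constants depending on $(n,d,\Lambda)$.

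If $nd=1$, then $h$ is even and affine on each half-line, and is therefore constant. If $nd\ge2$, we expand $h$ in spherical harmonics outside a ball that contains $\{\ell\le2\}$. Positive powers of $|y|_{\mathbf b}$ do not occur, since the gradient is square integrable. The multiple of the fundamental solution vanishes, as we see by taking in \eqref{e.harm} a radial $\psi$ that equals $0$ on this ball and $1$ near infinity. The term of degree one is $L(y)|y|_{\mathbf b}^{-nd}$, for a linear form $L=\sum_{j=0}^nv_j\cdot x_j$. Translation invariance gives $\sum_jv_j=0$, and symmetry makes all the $v_j$ equal, so $L=0$. Apart from a constant, only terms of degree at least two remain. Their sum is bounded by a constant times $|y|_{\mathbf b}^{-nd}\|\nabla_{x_0}h\|_{L^2(O)}$ outside a ball twice as large. This gives \eqref{e.harm2}.

\smallskip
\textit{Step 2: compactness.} Let $C_n := 2C_n'(n!\rho^{-n})^{1/2}$ and fix $M\ge M_n$. Suppose that the estimate fails along a sequence $R\to\infty$. The coefficient field and the unit vector $p$ may vary along the sequence, while $(d,\Lambda,\rho)$ stay fixed. We have $\kappa(R)>0$, as otherwise $\phi_n$ would be constant on $\{\ell>R\}$. Define
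\[
h_R(y) := \frac{R^{\frac{nd}2-1}}{\kappa(R)}\phi_n(Ry),\qquad\xi_R(y) := \frac{R^{\frac{nd}2}}{\kappa(R)}\big((a-\ab)V\big)_n(Ry).
\]
Then $\|\nabla_{x_0}h_R\|_{L^2(O)}^2\le n!\rho^{-n}$, and $\xi_R$ is bounded in $L^2(O)$ by \eqref{e.local}. We subtract a constant from $h_R$ and use the Poincar\'e and Rellich theorems on annuli (when $nd=1$, recall that $h_R$ is even). Along a subsequence, $\ab\to\mathbf b$ and $h_R\to h$ in $L^2_{\mathrm{loc}}(O)$, with weak convergence of the gradients in $L^2(O)$.

Let $g$ be a smooth vector field, symmetric in $y_1,\ldots,y_n$, with compact support in $O\cap\{\min_j|y_j|>0\}$. For fixed $m$ and large $R$, Lemma~\ref{l.replace} applies to the kernel $R^{-nd/2}g(\cdot/R)$, whose gradient has norm $O(R^{-1})$. Hence $\limsup_R|\int g\cdot\xi_R|\le C_{n,g}3^{-\alpha m/2}$ for every $m$. By density, $\xi_R\rightharpoonup0$ in $L^2(O)$.

For $\psi$ as in \eqref{e.harm}, the corrector equation \eqref{e.corr} reads $\int_O\nabla_{x_0}\psi\cdot(\ab\nabla_{x_0}h_R+\xi_R)=0$. Thus $h$ satisfies \eqref{e.harm}, and hence \eqref{e.harm2}. This contradicts our assumption that $\inf_c\|h_R-c\|_{L^2(\{M<\ell<2M\})}>C_nM^{-d/2}$ along the sequence.
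\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.decay}]
\textit{Step 1: a Caccioppoli inequality.} Let $r\ge4$ and $n_0\ge2$. Let $c=(c_n)$ be a sequence of real constants with $c_n=0$ for $n>n_0$. We show that
\begin{equation}\label{e.cacc}
\kappa(3r)^2\le\frac Cr\,\kappa(r/2)\Big(\kappa(r/2)+\|\1_{\{r<\ell<2r\}}(\phi-c)\|_\cK\Big).
\end{equation}
The last norm is finite by Lemma~\ref{l.hardy}. Let $\zeta(t) := \min(1,(t/r-1)_+)$. The gradient of $\zeta(\ell)(\phi-c)$ is the sum of $\zeta(\ell)V$ and of the field with kernels $(\phi_n-c_n)\zeta'(\ell)\nabla_{x_0}\ell$. We have $\sum_j|\nabla_{x_j}\ell|^2=2$ almost everywhere for $n \ge 1$. Symmetrizing as in \eqref{e.sym}, we see that the second field has norm $\sqrt2\,r^{-1}\|\1_{\{r<\ell<2r\}}(\phi-c)\|_\cK$. So the gradient belongs to $\cG$, and \eqref{e.corr} yields
\[
\la\zeta(\ell)V,Q\ra\le\frac{\sqrt2}r\|\1_{\{r<\ell<2r\}}(\phi-c)\|_\cK\,\|\1_{\{\ell>r\}}Q\|.
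\]
Next, $|\zeta(\ell)-\zeta(\ell')|\le2r^{-1}\1_{\{\ell>r\}}$. Since functions of $\ell'$ commute with $a$,
\[
\la\zeta(\ell')V,Q\ra\ge\|\zeta(\ell')^{\frac12}V\|^2\ge\kappa(2r+2)^2\ge\kappa(3r)^2.
\]
Finally, $\|\1_{\{\ell>r\}}Q\|\le\Lambda\kappa(r/2)$ by \eqref{e.local}. These bounds give \eqref{e.cacc}.

\smallskip
\textit{Step 2: iteration.} For the kernels with $n>n_0$, we use Lemma~\ref{l.hardy} with $\theta=-1$. By \eqref{e.sym}, their total contribution to the last norm in \eqref{e.cacc} is at most $12\,n_0^{-1/2}r\,\kappa(r)$. For $n\le n_0$, we choose $c_n$ by Lemma~\ref{l.low} with $R=r/M$. For all $M\ge\max(2,M_1,\ldots,M_{n_0})$ and all $r$ large enough in terms of $n_0$ and $M$, we obtain
\[
\kappa(3r)^2\le C\kappa(r/2)\Big(\big(r^{-1}+n_0^{-\frac12}\big)\kappa(r/2)+C_{n_0}M^{-1-\frac d2}\kappa(r/M)\Big).
\]
Fix $0<s<1+\frac d2$. We choose $n_0$, then $M$, then $r_0$, so that this inequality holds for $r\ge r_0$ and
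\[
C2^s\Big(\big(r_0^{-1}+n_0^{-\frac12}\big)2^s+C_{n_0}M^{s-1-\frac d2}\Big)\le3^{-2s}.
\]
The bound $\kappa(R)\le\sqrt\Lambda\,(3r_0/R)^s$ is clear for $R\le3r_0$. If it holds on $(0,R_1]$ with $R_1\ge3r_0$, then the last two displays extend it to $(0,6R_1]$. It therefore holds for all $R$.

\smallskip
\textit{Step 3: conclusion.} Since $s<1+\frac d2$ is arbitrary, summing over dyadic scales gives the bound on $V$. The bound on $Q$ follows in the same way from \eqref{e.local}. In particular $\|\ell V\|\le C$. Lemma~\ref{l.hardy} with $\theta=0$ and $r=0$ now applies to every $n\ge1$, and gives $\|\phi\|_\cK\le6\|\ell V\|$.
\end{proof}

\section{Optimal estimate of the two-point function}\label{s.two}

We compare the Laplace transforms in time of $S(k,t)$ and of $e^{-\frac t2k\cdot\ab k}$. For $k\in\Rd$ and $\lambda$ in the sector $\Sigma := \{\lambda\neq0:|\arg\lambda|<5\pi/6\}$, set
\[
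\cR_\lambda := (\lambda+H_k)^{-1},\qquad\Delta := \lambda+\frac12k\cdot\ab k.
\]
We give $\cK^1$ the squared norm $|\lambda|\|\psi\|_\cK^2+\|\nabla_k\psi\|^2$, and write $\|\cdot\|_*$ for the dual norm. The duality pairing extends $\la\cdot,\cdot\ra_\cK$ and is denoted in the same way. We have $|\lambda+x|\ge c(|\lambda|+x)$ for $\lambda\in\Sigma$ and $x\ge0$. Hence $|\Delta|\ge c(|\lambda|+|k|^2)$, and $\cR_\lambda$ maps the dual space to $\cK^1$ with norm at most $C$. For $z>0$, we put
\[
\gamma_1(z) := 1+z^{-\frac12},\qquad\gamma_2(z) := \log(e+z^{-1}),\qquad\gamma_j(z) := 1\quad(j\ge3).
\]

\begin{proposition}\label{p.res}
For all $k\in\Rd$ and $\lambda\in\Sigma$, we have $|\la\Omega,\cR_\lambda\Omega\ra_\cK-\Delta^{-1}|\le C\gamma_d(|\lambda|)$.
\end{proposition}

\begin{proof}
\textit{Step 1: two-scale expansion.} Let $W := \Omega+i\phi_k$, where $\phi_k$ is the corrector with slope $p=k$. By Proposition~\ref{p.decay}, $W\in\cK^1$. We have $\nabla_kW=i(V_k+Z_k)$, where
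\[
Z_k := (e^{ik\cdot b}-1)V_k+ik\,e^{ik\cdot b}\tilde\phi_k.
\]
Let $Q^\circ_k := Q_k-\ab k$. This field is orthogonal to $\cG$, and it is centered by Lemma~\ref{l.replace}. Define $X_k := aZ_k+(1-e^{ik\cdot b})Q_k^\circ$. Let $\sigma_k\in\cK$ be obtained by symmetrizing the kernels of $k\cdot Q_k^\circ$, so that $\sigma_{k,0}=0$. Since $|b|\le\ell$, Proposition~\ref{p.decay} gives
\begin{equation}\label{e.ZX}
\|Z_k\|+\|X_k\|+\|(1+\ell)^{\frac54}\sigma_k\|_\cK\le C|k|^2.
\end{equation}
We have $a\nabla_kW=i(\ab k+e^{ik\cdot b}Q_k^\circ+X_k)$. For $\psi\in\cK^1$,
\[
\la\nabla_k\psi,i\ab k\ra=\overline{\psi_0}\,k\cdot\ab k,\qquad\la\nabla_k\psi,ie^{ik\cdot b}Q^\circ_k\ra=\la\nabla\psi+ik\tilde\psi,iQ_k^\circ\ra=\la\psi,\sigma_k\ra_\cK.
\]
Therefore $(\lambda+H_k)W=\Delta\,\Omega+\res_\lambda$ in the dual of $\cK^1$, where
\begin{equation}\label{e.res}
\la\psi,\res_\lambda\ra_\cK=i\lambda\la\psi,\phi_k\ra_\cK+\frac i2\la\nabla_k\psi,X_k\ra+\frac12\la\psi,\sigma_k\ra_\cK.
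\end{equation}

\smallskip
\textit{Step 2: size of the residual.} The first two terms in \eqref{e.res} have squared dual norms at most $C|\lambda||k|^2$ and $C|k|^4$. For the third, recall from \eqref{e.pyth} that $\|\nabla\psi\|\le\|\nabla_k\psi\|$. By Lemma~\ref{l.hardy} with $\theta=-1$, the components of $\sigma_k$ with $nd\ge3$ together have squared dual norm at most $C\|\ell\sigma_k\|_\cK^2\le C|k|^4$. If $nd\le2$, then \eqref{e.ZX} bounds $\sigma_{k,n}$ in $L^1\cap L^2$ by $C|k|^2$. The squared dual norm of this component is then at most
\begin{equation}\label{e.lowdim}
C\int_{\R^{nd}}\frac{|\hat\sigma_{k,n}(\xi)|^2}{|\lambda|+|\xi|^2}\,\d\xi\le C|k|^4\gamma_{nd}(|\lambda|).
\end{equation}
Altogether,
\begin{equation}\label{e.resbound}
\|\res_\lambda\|_*^2\le C\big(|\lambda||k|^2+|k|^4\gamma_d(|\lambda|)\big).
\end{equation}

\smallskip
\textit{Step 3: the energy of $W$.} By \eqref{e.energy},
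\begin{equation}\label{e.eta}
\eta(k) := \Ee_k(W,W)-\frac12k\cdot\ab k=\Re\la Z_k,Q_k\ra+\frac12\la Z_k,aZ_k\ra.
\end{equation}
Since $V_k$, $Q_k$ and $\phi_k$ are real, there is no term of order three in $k$:
\begin{equation}\label{e.cos}
\Re\la Z_k,Q_k\ra=\big\la(\cos(k\cdot b)-1)V_k-k\sin(k\cdot b)\tilde\phi_k,\,Q_k\big\ra.
\end{equation}
In absolute value, this is at most $|k|^2(\|\ell V_k\|+\|\phi_k\|_\cK)\|\ell Q_k\|$. Hence $|\eta(k)|\le C|k|^4$.

\smallskip
\textit{Step 4: conclusion.} We use the identity $\Delta\cR_\lambda\Omega=W-\cR_\lambda\res_\lambda$ at $\lambda$ and at $\bar\lambda$. It gives
\[
\Delta\la\Omega,\cR_\lambda\Omega\ra_\cK=1-\la\Omega,\cR_\lambda\res_\lambda\ra_\cK,\qquad\Delta\la\Omega,\cR_\lambda\res_\lambda\ra_\cK=\la W,\res_\lambda\ra_\cK-\la\res_{\bar\lambda},\cR_\lambda\res_\lambda\ra_\cK.
\]
Moreover, $\la W,\res_\lambda\ra_\cK=\lambda\|W\|_\cK^2+\Ee_k(W,W)-\Delta=\lambda\|\phi_k\|^2_\cK+\eta(k)$. We arrive at
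\begin{equation}\label{e.exact}
\la\Omega,\cR_\lambda\Omega\ra_\cK-\frac1\Delta=\frac{\la\res_{\bar\lambda},\cR_\lambda\res_\lambda\ra_\cK-\lambda\|\phi_k\|_\cK^2-\eta(k)}{\Delta^2}.
\end{equation}
By Steps 2 and 3, the numerator is bounded by $C(|\lambda|+|k|^2)^2\gamma_d(|\lambda|)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Let $\Gamma_t\subseteq\Sigma$ be the contour, oriented upwards, made of the two rays $\{|\lambda|\ge1/t,\ \arg\lambda=\pm3\pi/4\}$ and of the arc of radius $1/t$ that joins them. By the spectral theorem and Cauchy's formula,
\begin{equation}\label{e.contour}
S(k,t)-e^{-\frac t2k\cdot\ab k}=\frac1{2\pi i}\int_{\Gamma_t}e^{\lambda t}\Big(\la\Omega,\cR_\lambda\Omega\ra_\cK-\frac1\Delta\Big)\d\lambda.
\end{equation}
The function $\gamma_d$ is non-increasing, and $\int_{\Gamma_t}|e^{\lambda t}||\d\lambda|=C/t$. For $t\ge1$, Proposition~\ref{p.res} thus yields
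\begin{equation}\label{e.Sbound}
\sup_{k\in\Rd}\big|S(k,t)-e^{-\frac t2k\cdot\ab k}\big|\le C\omega_d(t).
\end{equation}
For $t\le1$ this holds because $0\le S\le1$. We conclude by \eqref{e.S} and Plancherel's theorem.
\end{proof}

\begin{remark}
Let $\bar P_t$ be the semigroup of the model with constant coefficient $\ab$. Expanding the square and using \eqref{e.Sbound} gives $\|(P_t-\bar P_t)Y_0(f)\|^2\le C\omega_d(t)\|f\|_{L^2}^2$. This sharpens \cite[Proposition~4.1]{GMN}.
\end{remark}

\section{The next-order correction}\label{s.next}

In this section, constants may also depend on the fixed parameters $p$, $k$, $\lambda$ and $t$.

\subsection{Derivative of the bulk diffusion matrix}
For $d\le2$, the main term in \eqref{e.res} comes from the component $\sigma_{k,1}$. We start by computing its integral.

\begin{lemma}\label{l.deriv}
Let $d\le2$. For every $p\in\Rd$,
\begin{align}
p\cdot\ab'p&=\int_\Rd p\cdot Q_{p,1}(y)\,\d y\label{e.deriv1}\\
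&=\int_{B_1}\Er\big[V_p(\mu)\cdot D_ya(\mu)\,V_p(\mu+\delta_y)\big]\,\d y.\label{e.deriv2}
\end{align}
\end{lemma}

\begin{proof}
We drop the index $p$, and denote the expression in \eqref{e.deriv2} by $\mathsf c$.

\smallskip
\textit{Step 1: a bound on the difference operator.} Let $|F|_1^2 := \rho\int\|D_yF\|^2\d y$. We claim that
\begin{equation}\label{e.D12}
|V|_1+|Q|_1\le C,\qquad\text{locally uniformly in }\rho.
\end{equation}
The orthogonal projection $\Pi$ onto $\cG$ acts separately on each kernel, so it contracts $|\cdot|_1$ by \eqref{e.fock}. The matrix $B := \id-a/\Lambda$ has norm at most $\vartheta := 1-1/\Lambda$. From $D_y(BF)=B(\mu+\delta_y)D_yF+(D_yB)F$, and since $D_yB=0$ for $y\notin B_1$, we get
\[
\|\Pi BF\|\le\vartheta\|F\|,\qquad|\Pi BF|_1\le\vartheta|F|_1+C\|F\|.
\]
Equation \eqref{e.corr} says that $V=\sum_{j\ge0}(\Pi B)^jp$, and this series converges for $|\cdot|_1$. The same product rule gives the bound on $Q$.

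\smallskip
\textit{Step 2: $\mathsf c=\int p\cdot Q_1$.} Since $D_yQ=aD_yV+(D_ya)V(\mu+\delta_y)$, we have
\[
\mathsf c=\int_\Rd\big(\la V,D_yQ\ra-\la Q,D_yV\ra\big)\d y=\sum_{n\ge0}\frac{\rho^n}{n!}\int_{E_n}\big(V_n\cdot Q_n'-Q_n\cdot V_n'\big),
\]
where $Q_n' := \int Q_{n+1}\,\d x_{n+1}$ and $V_n' := \int V_{n+1}\,\d x_{n+1}$. These functions belong to $L^2(E_n)$, because $(1+|y|)^{-5/4}\in L^2(\Rd)$. For the same reason, the sums and integrals converge absolutely. For the first product, they are bounded by $C(\|V\|+|V|_1)\|(1+\ell)^{5/4}Q\|$, and the second product is similar. The function $V_1$ is odd, so the term $n=0$ equals $\int p\cdot Q_1$.

We show that the terms with $n\ge1$ vanish. Let $\chi\in C_c^\infty(\Rd)$ be equal to $1$ on $B_1$. On $E_{n+1}$, set $\chi_R := \chi((x_{n+1}-\bar x)/R)$, where $\bar x$ is the barycenter of $x_0,\ldots,x_n$. Since $d\le2$, the gradient of $\chi_R$ is bounded in $L^2(\d x_{n+1})$ as $R\to\infty$. It is supported in $\{\ell\ge R\}$. As $\phi_{n+1}\in L^2$, it follows that $\nabla_{x_0}\int\chi_R\,\phi_{n+1}\,\d x_{n+1}\to V_n'$ in $L^2(E_n)$. Hence $\int Q_n\cdot V_n'=0$ by \eqref{e.corr}.

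Next, let $\psi\in C_c^\infty(E_n)$ be symmetric. We test \eqref{e.corr} with the symmetrization of $\psi(x_0,\ldots,x_n)\chi_R$ on $E_{n+1}$. The terms in which the derivative falls on $\chi_R$ tend to zero, because $Q_{n+1}\in L^2$. In the limit we get $\int\nabla_{x_0}\psi\cdot Q_n'=0$. By density, $\int V_n\cdot Q_n'=0$.

\smallskip
\textit{Step 3: $\mathsf c=p\cdot\ab'p$.} Let $\nu$ be an independent Poisson process of intensity $h\in(0,1)$, and let $\E$ be the joint expectation. Let $V^{(h)}$ be the field \eqref{e.corr} at density $\rho+h$, and set
\[
\hat V := \E[V^{(h)}(\mu+\nu)\,|\,\mu],\qquad\hat Q := \E[(aV^{(h)})(\mu+\nu)\,|\,\mu].
\]
The kernels of $\hat V$ and $\hat Q$ under $\Pr$ are those of $V^{(h)}$ and $aV^{(h)}$ under $\mathbb P_{\rho+h}$. Thus $\hat V-p\in\cG$, $\hat Q\perp\cG$ and $\Er[\hat Q]=\ab(\rho+h)p$. It follows that
\begin{align}
p\cdot\big(\ab(\rho+h)-\ab(\rho)\big)p&=\la V,\hat Q-a\hat V\ra\notag\\
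&=\E\big[V(\mu)\cdot\big(a(\mu+\nu)-a(\mu)\big)V^{(h)}(\mu+\nu)\big],\label{e.couple}
\end{align}
and that $\|\hat V-V\|^2\le\la\hat V-V,a\hat V-\hat Q\ra$. Since $a(\mu+\nu)=a(\mu)$ when $\nu(B_1)=0$, the conditional Cauchy--Schwarz inequality gives $\|\hat Q-a\hat V\|\le Ch^{1/2}$. Hence $\hat V\to V$ in $\cL^2$ as $h\to0$. The same then holds for $V^* := \E[\1_{\{\nu(B_1)=0\}}V^{(h)}(\mu+\nu)\,|\,\mu]$.

By Mecke's formula and \eqref{e.D12}, $\E[\nu(B_1)|V^{(h)}(\mu+\nu)|^2]\le Ch$. The event $\{\nu(B_1)\ge2\}$ has probability $O(h^2)$ and is independent of $\mu$, so it contributes $O(h^{3/2})$ to \eqref{e.couple}. The event $\{\nu(B_1)=1\}$ contributes
\[
h\int_{B_1}\Er\big[V(\mu)\cdot D_ya(\mu)\,V^*(\mu+\delta_y)\big]\,\d y.
\]
The function $(y,\mu)\mapsto V^*(\mu+\delta_y)$ is bounded in $L^2(B_1;\cL^2)$ by \eqref{e.D12}. It converges to $V(\mu+\delta_y)$ in $L^1$, because $\rho\int_{B_1}\Er|F(\mu+\delta_y)|\,\d y=\Er[\mu(B_1)|F|]\le C\|F\|$ for every $F$. It therefore converges weakly in $L^2$. We divide \eqref{e.couple} by $h$ and let $h\to0$.
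\end{proof}

\subsection{Asymptotics of the resolvent}

\begin{proof}[Proof of Theorem~\ref{t.next}]
\textit{Step 1: reduction to real $\lambda$.} Let $\eps := 1/N$ and $\gamma := \gamma_d(\eps^2)$, so that $\eps^2\gamma\sim\omega_d(N^2)$. By \eqref{e.S}, \eqref{e.Sbound} and dominated convergence, it suffices to prove that, for fixed $k$ and $t>0$,
\[
\frac{S(\eps k,\eps^{-2}t)-e^{-\frac t2k\cdot\ab k}}{\eps^2\gamma}\longrightarrow\Theta(k,t).
\]
We keep the notation $\Delta=\lambda+\frac12k\cdot\ab k$. From now on, $\cR$, $\res$, $W$ and $\|\cdot\|_*$ refer to the parameters $(\eps^2\lambda,\eps k)$. By \eqref{e.contour}, the ratio above equals
\[
\frac1{2\pi i}\int_{\Gamma_t}e^{\lambda t}h_\eps(\lambda)\,\d\lambda,\qquad\text{where}\quad h_\eps(\lambda) := \frac1\gamma\Big(\la\Omega,\cR\Omega\ra_\cK-\frac1{\eps^2\Delta}\Big).
\]
The functions $h_\eps$ are holomorphic in $\Sigma$. By Proposition~\ref{p.res}, they are bounded by a fixed multiple of $1+|\lambda|^{-1/2}$. By Vitali's theorem and dominated convergence, it is enough to show that for each real $\lambda>0$, the number $h_\eps(\lambda)$ tends to the Laplace transform of $\Theta(k,\cdot)$. This transform equals
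\begin{equation}\label{e.target}
\frac{\rho\,(k\cdot\ab'k)^2}{8\Delta^2}\,L_d\quad\text{if }d\le2,\qquad\quad\frac{\mathsf B(k)}{\Delta^2}-\frac{k\cdot\mathbf mk}\Delta\quad\text{if }d\ge3,
\end{equation}
where $L_1 := \frac12\big(\ab(\lambda+\frac14\ab k^2)\big)^{-1/2}$ and $L_2 := (4\pi\sqrt{\det\ab})^{-1}$.

\smallskip
\textit{Step 2: the case $d\le2$.} Here $\gamma\to\infty$. Let $\sigma\in\cK$ have $\sigma_{k,1}$ as its only nonzero component. By \eqref{e.res}--\eqref{e.lowdim}, we have $\|\sigma\|_*^2\le C\gamma$ and $\|\res-\frac12\eps^2\sigma\|_*^2\le C\eps^4\gamma_{2d}(\eps^2)=o(\eps^4\gamma)$. With $u := \cR\sigma$, the identity \eqref{e.exact} becomes
\begin{equation}\label{e.h}
h_\eps(\lambda)=\frac{\la\sigma,u\ra_\cK}{4\gamma\Delta^2}+o(1).
\end{equation}
Let $v$ be defined like $u$, with $\ab$ in place of $a$. Its only nonzero component is given by
\[
\hat v_1(\xi)=\frac{\hat\sigma_{k,1}(\xi)}{\eps^2(\lambda+\frac14k\cdot\ab k)+\xi\cdot\ab\xi}.
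\]
The function $\hat\sigma_{k,1}$ is bounded, continuous and square integrable, and $\hat\sigma_{k,1}(0)=k\cdot\ab'k$ by \eqref{e.deriv1}. Therefore
\begin{equation}\label{e.loop}
\frac{\la v,\sigma\ra_\cK}\gamma=\frac\rho{2\gamma}\int_\Rd\frac{|\hat\sigma_{k,1}(\xi)|^2}{\eps^2(\lambda+\frac14k\cdot\ab k)+\xi\cdot\ab\xi}\frac{\d\xi}{(2\pi)^d}\longrightarrow\frac\rho2(k\cdot\ab'k)^2L_d.
\end{equation}
The equations for $u$ and $v$ give
\begin{equation}\label{e.uv}
\la v,\sigma\ra_\cK-\la\sigma,u\ra_\cK=\frac12\la\nabla_{\eps k}v,(a-\ab)\nabla_{\eps k}u\ra.
\end{equation}
In view of \eqref{e.target}--\eqref{e.loop}, it remains to see that this is $o(\gamma)$.

Both gradients in \eqref{e.uv} have norm at most $C\gamma^{1/2}$. The only kernel of $\nabla_{\eps k}v$ is $g(y) := e^{i\eps k\cdot y/2}(-\nabla+\frac i2\eps k)v_1(y)$. The formula for $\hat v_1$ shows that $\|\nabla g\|_{L^2}\le C$. Treating the frequencies $|\xi|\le1$ in $L^\infty$ and the others in $L^2$, we also get, for fixed $m$,
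\[
\|g\|_{L^2(B_{K_m+1})}\le C_m\Big(1+\int_{|\xi|\le1}\frac{\d\xi}{\eps+|\xi|}\Big)=o(\gamma^{\frac12}).
\]
Indeed, the integral is $O(|\log\eps|)$ if $d=1$ and $O(1)$ if $d=2$. Let $G$ be obtained by multiplying $g$ by a smooth function that equals $0$ on $B_{K_m}$ and $1$ outside $B_{K_m+1}$. Then $\|G-\nabla_{\eps k}v\|+\|\nabla G_1\|_{L^2}=o(\gamma^{1/2})$. We apply Lemma~\ref{l.replace} in case (b), with $n=1$, $R=0$ and $f=2(\sigma-\eps^2\lambda u)$, which is bounded in $\cK$. It bounds \eqref{e.uv} by $(C3^{-\alpha m/2}+o(1))\gamma$. Since $m$ is arbitrary, this is $o(\gamma)$.

\smallskip
\textit{Step 3: the case $d\ge3$.} Here $\gamma=1$. For $\lambda>0$, the number $\la\Omega,\cR\Omega\ra_\cK^{-1}$ is the minimum of $\eps^2\lambda\|\psi\|_\cK^2+\Ee_{\eps k}(\psi,\psi)$ over the $\psi\in\cK^1$ with $\psi_0=1$. Writing $\psi=W+\eps^2\chi$, we get
\begin{equation}\label{e.var}
\la\Omega,\cR\Omega\ra_\cK^{-1}=\eps^2\Delta+\eps^4\Big(\lambda\|\phi_k\|^2_\cK+\eps^{-4}\eta(\eps k)+\min_{\chi_0=0}J_\eps(\chi)\Big),
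\end{equation}
where, by \eqref{e.res},
\begin{multline*}
J_\eps(\chi) := \Re\Big(2i\lambda\la\eps\chi,\phi_k\ra_\cK+i\la\nabla_{\eps k}\chi,\eps^{-2}X_{\eps k}\ra+\la\chi,\sigma_k\ra_\cK\Big) \\ +\lambda\|\eps\chi\|_\cK^2+\Ee_{\eps k}(\chi,\chi).
\end{multline*}
By Proposition~\ref{p.decay} and dominated convergence, $\eps^{-2}Z_{\eps k}$ and $\eps^{-2}X_{\eps k}$ converge in $\cL^2$ to homogeneous quadratic polynomials in $k$. We call the second limit $X^0_k$. Similarly, by \eqref{e.eta} and \eqref{e.cos}, $\eps^{-4}\eta(\eps k)$ converges to a homogeneous quartic polynomial. Since $d\ge3$, Lemma~\ref{l.hardy} provides an element $A_k\in\cG$, quadratic in $k$, such that $\la\chi,\sigma_k\ra_\cK=\la\nabla\chi,A_k\ra$ for all $\chi \in \cK^1$. We claim that
\[
\min_{\chi_0=0}J_\eps\longrightarrow\min_{\cG}J,\qquad\text{where}\quad J(\Xi) := \Re\la\Xi,iX_k^0+A_k\ra+\frac12\la\Xi,a\Xi\ra.
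\]
The upper bound holds because $J_\eps(\chi)\to J(\nabla\chi)$ for fixed $\chi$, and $\nabla\cK^1$ is dense in $\cG$. For the lower bound, \eqref{e.resbound} shows that the minimizers satisfy $\|\eps\chi_\eps\|_\cK+\|\nabla\chi_\eps\|\le C$. Along a subsequence, $\nabla\chi_\eps\rightharpoonup\Xi\in\cG$. Any weak limit of $\eps\chi_\eps$ in $\cK$ has zero gradient and zero component of order $0$, so $\eps\chi_\eps\rightharpoonup0$. Since $e^{-i\eps k\cdot b}$ tends strongly to the identity, we also have $\nabla_{\eps k}\chi_\eps\rightharpoonup\Xi$. Weak lower semicontinuity then gives $\liminf J_\eps(\chi_\eps)\ge J(\Xi)$, which proves the claim.

The minimum of $J$ is a homogeneous quartic polynomial in $k$. So the bracket in \eqref{e.var} tends to $\lambda\|\phi_k\|_\cK^2+\mathsf P(k)$ for a homogeneous quartic $\mathsf P$, and $h_\eps(\lambda)\to-\Delta^{-2}(\lambda\|\phi_k\|^2_\cK+\mathsf P(k))$. This is \eqref{e.target}, with
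\[
k\cdot\mathbf mk := \|\phi_k\|_\cK^2,\qquad\mathsf B(k) := \tfrac12(k\cdot\ab k)(k\cdot\mathbf mk)-\mathsf P(k).
\]
By \eqref{e.energy}, $\mathbf m=0$ if and only if $\ab=\Er[a]$.

\smallskip
\textit{Step 4: an example with $\Theta\not\equiv0$.} Take $\a_\circ(\mu) := (1+\delta\1_{\{\mu(B_1)\ge2\}})\id$ with $0<\delta\le\Lambda-1$, and let $|p|=1$. Then $D_ya=\delta\1_{B_1}(y)\1_{\{\mu(B_1)=0\}}\id$, and $\|V_p-p\|\le\delta$ by \eqref{e.corr}. Mecke's formula gives
\[
\rho\int_{B_1}\Er\big[\1_{\{\mu(B_1)=0\}}|V_p(\mu+\delta_y)-p|^2\big]\,\d y\le\|V_p-p\|^2.
\]
For $d\le2$, \eqref{e.deriv2} thus yields $p\cdot\ab'p=\delta|B_1|e^{-\rho|B_1|}+O(\delta^2)$, which is nonzero for small~$\delta$.

For $d\ge3$, set $\theta_{jl} := \1_{\{|x_j-x_l|<1\}}$. The kernel of order two of $ap$ is a nonzero multiple of $\theta_{01}\theta_{02}\,p$. If $\mathbf m=0$, then $ap\perp\cG$, so the distribution $\sum_{j=0}^2p\cdot\nabla_{x_j}\prod_{l\neq j}\theta_{jl}$ vanishes. But near the point $(x_0,x_1,x_2)=(0,p,-p/2)$, this distribution equals $p\cdot\nabla_{x_0}\theta_{01}$, which is not zero. Hence $\mathbf m\neq0$.
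\end{proof}

\section{Optimal rate in the Green--Kubo formula}\label{s.gk}

\begin{proof}[Proof of Theorem~\ref{t.gk}]
We write $U := \cu_m$, $L := 3^m$ and $\phi := \phi_p$. All functions in this proof are real.

\smallskip
\textit{Step 1: a variational formula for the error.} By the spectral theorem (see also \cite[Lemma~5.2]{GMN}), the time integral in the definition of $\GK$ is the supremum of $2F_{p,m}(v)-\lambda\|v\|^2-\Ee(v,v)$ over $v\in\cH^1_0(U)$. By \eqref{e.mecke}, this gives
\[
\GK(\lambda,m,p)=\inf_{v\in\cH^1_0(U)}\Big(\frac{\lambda\|v\|^2}{\rho|U|}+\frac12\fint_U\la p+\partial v(x),a^x(p+\partial v(x))\ra\,\d x\Big).
\]
We write $p+\partial v(x)=V_p^x+Z(x)$, with $Z(x) := \partial v(x)-(\nabla\phi)^x$. By \eqref{e.T} and \eqref{e.corr}, the cross term vanishes:
\[
\int_U\la Z(x),Q_p^x\ra\,\d x=\la\nabla T_0v,Q_p\ra-|U|\la\nabla\phi,Q_p\ra=0.
\]
Using \eqref{e.energy}, we obtain
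\begin{equation}\label{e.gkvar}
\GK(\lambda,m,p)-\frac12p\cdot\ab p=\inf_{v\in\cH^1_0(U)}\Big(\frac{\lambda\|v\|^2}{\rho|U|}+\frac12\fint_U\la Z(x),a^xZ(x)\ra\,\d x\Big)\ge0.
\end{equation}
The choice $v=0$ bounds this by $\frac\Lambda2\|\nabla\phi\|^2$. This proves the upper bound for $\lambda\ge1$. By \eqref{e.energy}, it also shows that the difference vanishes when $p\cdot\ab p=\Er[p\cdot ap]$.

\smallskip
\textit{Step 2: the upper bound.} Let $\zeta(x_0,\ldots,x_n) := \min(1,\min_j\dist(x_j,U^c))$. Define $v$ by the kernels $v_0=0$ and $v_{n+1}=\zeta\phi_n\in H^1_0(U^{n+1})$. Then $\|v\|^2\le\rho|U|\|\phi\|_\cK^2$, and the kernels of $Z(x_0)$ are
\[
(\zeta-1)\nabla_{x_0}\phi_n+\phi_n\nabla_{x_0}\zeta.
\]
Fix an element of $E_n$, and consider its translates. Those with $x_0\in U$ and $\zeta<1$ have measure at most $2dL^{d-1}(1+\ell)$. Those with $\zeta>0$ form a box with sides at most $L$, and those with $0<\zeta<1$ form its boundary layer of width one, whose measure is at most $2dL^{d-1}$. Moreover, $\sum_j|\nabla_{x_j}\zeta|^2\le\1_{\{0<\zeta<1\}}$. Symmetrizing the second term as in \eqref{e.sym}, we get
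\[
\int_U\|Z(x)\|^2\,\d x\le4dL^{d-1}\Big(\|(1+\ell)^{\frac12}\nabla\phi\|^2+\|\phi\|_\cK^2\Big).
\]
By Proposition~\ref{p.decay}, the function $v$ belongs to $\cH^1_0(U)$, and \eqref{e.gkvar} is at most $C(\lambda+L^{-1})$.

\smallskip
\textit{Step 3: the lower bound.} Assume that $\nabla\phi\neq0$, and let $v\in\cH^1_0(U)$ be arbitrary. In this step, constants may depend on $\a_\circ$ and $p$. Fix $n\ge1$ such that $\nabla_{x_0}\phi_n\neq0$. The kernel of order $n$ of $\partial v(x_0)$ vanishes when $x_1\notin U$. The set of $x_0\in U$ with $x_0+y_1\notin U$ has measure at least $L^{d-1}\min(1,|y_1|_\infty)$. Therefore
\begin{equation}\label{e.lb1}
\fint_U\|Z(x)\|^2\,\d x\ge\frac1L\,\frac{\rho^n}{n!}\int_{E_n}\min(1,|y_1|_\infty)\,|\nabla_{x_0}\phi_n|^2\ge\frac cL.
\end{equation}
Next, choose $G\in\cL^2$ with a single nonzero kernel $G_n\in C_c^\infty$, such that $\la G,\nabla\phi\ra=1$. Choose also $\chi\in C_c^\infty(\cu_0)$ with $\int\chi=1$. Then
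\[
1=\fint_U\chi(x/L)\la G^x,\partial v(x)-Z(x)\ra\,\d x\le C\Big(\frac{\|v\|^2}{|U|}+\fint_U\|Z(x)\|^2\,\d x\Big)^{\frac12},
\]
where the term containing $\partial v$ was integrated by parts in $x$, at the level of kernels. Hence \eqref{e.gkvar} is at least $c\min(\lambda,1)$. Together with \eqref{e.lb1}, this completes the proof.
\end{proof}

\end{document}
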